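# Subquadratic sampling from network polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct and analyze a sampler for the uniform distribution on polytopes whose constraints come from a graph. For the flow polytope of any capacitated network with $m$ arcs, its expected running time is $\tilde O(m^{3/2+\delta})$ for every fixed $\delta>0$. For a polytope in $\mathbb R^n$ given by $m$ inequalities in at most two variables each, the time is $\tilde O(m\sqrt n)$. No warm start or rounding is assumed, and accuracy and aspect ratio enter only through logarithms. The best published bounds for both families are at least quadratic. The method anneals a logarithmic barrier and simulates a kinetic process that collides with one constraint at a time. The analysis rests on a convergence rate that does not depend on the number of constraints, and on a sparse, stable generating set for the cycle space of a weighted graph.

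## 1 Introduction

Many problems of counting and inference require a uniformly random point of a high-dimensional polytope. In optimization, graph structure in the constraints has long been put to use: an interior-point method takes about $\sqrt m$ steps, and on a network each step costs nearly linear time. Samplers have not shown a comparable gain. The fastest published one takes of order $m$ steps, so it would remain quadratic even if a step cost no more than reading the input. In this article we show that the interior-point exponent can be reached for the two basic families of network polytopes.

Let $G$ be a connected directed multigraph with $m$ arcs and incidence matrix $\partial$. Given demands $d$ and capacities $u$, the *flow polytope* is

$$\{f\in\mathbb R^m:\ \partial f=d,\ \ 0\le f\le u\}. \tag{FP}$$

In the second family the variables sit on the vertices. A *two-variable polytope* has the form

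$$\{x\in\mathbb R^n:\ a_e\cdot x+b_e\ge0,\ e=1,\dots,m\}, \tag{TV}$$

where each $a_e$ has at most two nonzero entries.

### 1.1 Motivation and related work

**Flows and tables.** Transportation polytopes with prescribed zeros and cell bounds, including all faces of the Birkhoff polytope, are of the form (FP). Sampling from transportation polytopes underlies the generation of contingency tables with large margins [DKM97].

**Linear extensions.** Order polytopes, polytopes of Lipschitz functions on a graph and fractional independent set polytopes are of the form (TV). Sorting a uniform point of the order polytope gives a uniform linear extension [Sta86]. The $O(n^3\log n)$ sampler of Bubley and Dyer [BD99] was recently improved to $O(n^2\log n)$ by Wang [Wan26].

**General polytopes.** The Dikin walk takes $\tilde O(mn)$ steps from a warm start [KN12]. Riemannian Hamiltonian Monte Carlo reduces this to $\tilde O(mn^{2/3})$ [LV18] and $\tilde O(m^{1/3}n^{4/3})$ [GKV24]. Gu, Shi, Tian and Yang [GSTY26] need $\tilde O(m)$ steps from a cold start, each of cost $O(mn^{\omega-1})$. Every step of these methods reads all constraints. We know of no published subquadratic bound for (FP) or (TV).

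**Optimization on networks.** Interior-point methods solve flow problems and their generalizations in time $\tilde O(m^{3/2})$ [DS08] and $\tilde O(m\sqrt n)$ [LS14]. Minimum-cost flow can now be solved in almost linear time [CKL+22].

### 1.2 Contributions and overview

We prove a general bound (Theorem 3.1) in terms of a preconditioner that can be updated and queried one constraint at a time. We then construct such preconditioners for (FP) and (TV). Table 1.1 summarizes the outcome.

*Table 1.1. Running times, up to logarithmic factors. In the last row, $m$ counts the arcs of an acyclic graph generating the order.*

| Problem | Best published bound | This article |
|---|---|---|
| Flow polytope | $m$ steps, each of cost at least $m$ | $m^{3/2+\delta}$ |
| Two-variable polytope | $m$ steps, each of cost at least $m$ | $m\sqrt n$ |
| Linear extension | $n^2$ | $(m+n)\sqrt n$ |

Several ingredients are known. The accelerated annealing schedule comes from [CV18], and its barrier version from [LV18]. Reflection at individual terms of a potential is due to [PW12, BVD18], and centering the forces at a reference point to [BFR19]. Inspecting a constraint only when it could have been reached appears in [MV19], and thinning on time windows is analyzed in [LL26]. Our convergence proof uses the modified $L^2$ method [DMS15], applied to velocity jump processes in [ADNR21] and sharpened in [FLL26].

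Two points require new arguments. First, the general rate in [ADNR21] deteriorates with the number of terms. We obtain a rate free of this number by adding a thermalizing jump for each constraint (Lemma 4.4). Second, the usual tree preconditioner is too slow for flows, because a collision at a tree arc changes the velocity across an entire cut. We replace the fundamental cycles by a family in which each arc occurs only a few times (Lemma 4.6). Cycle bases of low congestion were constructed in [FH21]; here we also need stability in a weighted Euclidean norm.

Section 2 collects assumptions and known tools. Section 3 describes the method and states the theorems, which are proved in Section 4. Section 5 lists what remains open.

## 2 Preliminaries

**Notation.** We consider a polytope $K=\{x\in\mathbb R^n: s_e(x)\ge0,\ e\le m\}$ with slacks $s_e(x)=a_e\cdot x+b_e$, where $a_e\neq0$. Distances between laws are in total variation, and $\varepsilon\in(0,1/2]$ is the required accuracy. As in [GSTY26], time is counted in the real RAM model. Elementary functions and scalar uniform, exponential and Gaussian variates have unit cost.

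**Assumption 2.1.** We have $s_i(x)=x_i$ for $i\le n$. A point $z$ and a number $R\ge2$ are given such that, for all $e$, $s_e(z)\ge1$, $|a_e|\le R$, and $s_e\le R$ on $K$.

**Example 2.1.** For (FP), suppose that we are given a feasible flow with $1\le z_e\le u_e-1$ on every arc. Any strictly feasible flow has this property after rescaling. Take as coordinates the flows on the arcs outside a spanning tree, and omit constraints that are constant. Then Assumption 2.1 holds with at most $2m$ constraints and $R=\max(m,\max_e u_e)$.

**Example 2.2.** For (TV), suppose that $K$ contains the unit ball about $z$ and lies in the ball of radius $R/2$ about $z$. Normalize the $a_e$, discard constraints that miss the larger ball, translate $z$ to $(R/2,\dots,R/2)$, and add the constraints $x_i\ge0$. Then Assumption 2.1 holds.

Put
$$\eta=(\varepsilon/(mR))^{p_0},\qquad \Lambda=\log(1/\eta).$$
The symbol $\tilde O$ hides powers of $\Lambda$, and $C$ denotes constants independent of the input and of $p_0$. The constant $p_0$ is chosen last. It is so large that each of the finitely many polynomials in $m,R,1/\varepsilon,\Lambda$ arising below is at most $\eta^{-1/10}$.

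**Assumption 2.2.** There are $q,\mathcal T=\tilde O(m^2)$ with the following properties. All the numbers $a_e\cdot x$ can be computed from $x$ in time $qm$. Given weights $c_e\in[\eta^6,\eta^{-6}]$, let $H=\sum_ec_ea_ea_e^\top$. In expected time $qm$, and with probability at least $1-\eta$, one can construct a matrix $\Sigma$ with
$$\Sigma\succeq H^{-1},\qquad \operatorname{tr}(H\Sigma)\le\mathcal T. \tag{2.1}$$
It is represented so that one can:

1. draw from $N(0,\Sigma)$ in time $qm$;
2. maintain a vector $y$, initially zero, under the operations "add a multiple of $a_e$ to $y$" and "return $a_e\cdot\Sigma y$", each in time $q$.

Note that (2.1) forces $\mathcal T\ge n$.

### 2.1 Log-concave measures

Marginals of log-concave measures are log-concave. For $\pi\propto e^{-V}$ with $\nabla^2V\succ0$, the Brascamp–Lieb inequality states that $\operatorname{Var}_\pi h\le\mathbb E_\pi[\nabla h\cdot(\nabla^2V)^{-1}\nabla h]$, also after restriction to a convex set [BL76]. If $\nabla^2V\succeq\lambda I$, the logarithmic Sobolev inequality gives $\mathrm{KL}(\nu\|\pi)\le(2\lambda)^{-1}\mathbb E_\nu|\nabla\log(d\nu/d\pi)|^2$ [BGL14]. A log-concave density $\varrho$ on $\mathbb R$ with mean $\mu$ and standard deviation $\sigma$ satisfies (see [LV07, Section 5])
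$$\varrho(y)\le C\sigma^{-1}e^{-|y-\mu|/(C\sigma)}. \tag{2.2}$$

### 2.2 Graph algorithms

For a spanning tree, $P_e$ denotes the tree path joining the ends of $e$. For edge lengths $c_e$, we write $c(W)$ for the length of a walk $W$. We use three published results, stated for graphs with at most $m$ edges.

**(G1)** [AN19] A connected multigraph with positive lengths and $m'$ edges has a spanning tree with $\sum_ec(P_e)/c_e=\tilde O(m')$, computable in time $\tilde O(m')$. Given numbers $p_e>0$, repeating each edge $\lceil m'p_ec_e/\sum_f p_fc_f\rceil$ times yields a tree with $\sum_ep_ec(P_e)\le\tilde O(1)\sum_ep_ec_e$.

**(G2)** [ST11, ST14] For a weighted graph with $n$ vertices and Laplacian $L$, one can find, with probability $1-\eta$, a reweighted subgraph with $\tilde O(n)$ edges whose Laplacian lies between $L/2$ and $L$. Symmetric diagonally dominant systems with $O(m)$ nonzero entries can be solved to relative error $\eta^{O(1)}$ in the energy norm. Both tasks take expected time $\tilde O(m)$.

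**(G3)** [CKL+22, Theorem 5.1, initialization only] There is $\gamma=m^{o(1)}$ with the following property. In a simple graph with $n'$ vertices and maximum degree $\Delta$, one can find in expected time $\gamma m$ a subgraph with at most $\gamma n'$ edges and, for each edge of the graph, a path in the subgraph joining its ends. Each path has at most $\gamma$ edges, and each vertex lies on at most $\gamma\Delta$ paths. These properties can be checked, so failures are removed by repetition.

## 3 The sampling method

### 3.1 Annealed targets

Extend the logarithmic barrier to a convex $C^2$ function on $\mathbb R$:
$$\ell(s)=-\log s\quad(s\ge\eta),\qquad \ell(s)=-\log\eta+e^{1-s/\eta}-1\quad(s<\eta).$$
Both $|\ell'|$ and $\ell''$ are decreasing, and
$$\ell'<0,\qquad s|\ell'(s)|\le1,\qquad \ell''(s)=|\ell'(s)|/\max(s,\eta). \tag{3.1}$$

For $w,\lambda>0$, put $\lambda_e=\lambda$ if $e\le n$ and $\lambda_e=0$ otherwise. Let
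$$\varphi_e(s)=w\ell(s)+\tfrac12\lambda_e(s-s_e(z))^2,\qquad V=\sum_e\varphi_e(s_e),\qquad \pi_{w,\lambda}\propto e^{-V}.$$
Thus $V=w\Phi+\lambda Q$ with $\Phi=\sum_e\ell(s_e)$ and $Q=\frac12|x-z|^2$.

The schedule starts from $w_0=n/m$ and $\lambda_0=\eta^{-5}$ and has two stages.

1. Divide $\lambda$ repeatedly by $1+1/(20\Lambda\sqrt n)$, stopping at $\lambda_*=1/(nR^2)$.
2. Divide $w$ repeatedly by $1+1/(20\Lambda\sqrt{wm+1})$, stopping at $w_*=1/(2m\Lambda)$.

The last step of each stage is shortened if necessary. There are $\tilde O(\sqrt n)$ targets.

### 3.2 Collision dynamics

Fix a target $\pi$ and *reference slacks* $\hat s_e\ge\eta$. We call them *admissible* if each $\hat s_e$ lies between the first and third quartiles of $s_e$ under $\pi$. Apply Assumption 2.2 to the weights $c_e=\varphi_e''(\hat s_e)=w/\hat s_e^2+\lambda_e$, and define
$$\alpha_e=(a_e\cdot\Sigma a_e)^{1/2},\qquad F_e(s)=\varphi_e'(s)-\varphi_e'(\hat s_e),\qquad g=\sum_e\varphi_e'(\hat s_e)a_e.$$
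Writing $F_e$ for $F_e(s_e(x))$, we have $\nabla V=g+\sum_eF_ea_e$.

For a velocity $v$, let $\xi_e=a_e\cdot v/\alpha_e$. *Setting $\xi_e$ to $\xi'$* means adding $(\xi'-\xi_e)\Sigma a_e/\alpha_e$ to $v$. The process starts with $v\sim N(0,\Sigma)$ and follows $\dot x=v$, $\dot v=-\Sigma g$ between jumps of three kinds:

- *reflection at $e$*, at rate $\alpha_e(F_e\xi_e)_+$, sets $\xi_e$ to $-\xi_e$;
- *thermalization at $e$*, at rate $\alpha_e|F_e|$, sets $\xi_e$ to a fresh $N(0,1)$ variable;
- *refreshment*, at rate $1$, redraws $v$ from $N(0,\Sigma)$.

### 3.3 Simulation

Measuring time from the last refreshment, we have
$$v_t=v_0+\Sigma(y_1-tg),\qquad x_t=x_0+tv_0+\Sigma(ty_1-y_2-\tfrac12t^2g).$$
Here a velocity change $\theta\Sigma a_e$ at time $t'$ adds $\theta a_e$ to $y_1$ and $t'\theta a_e$ to $y_2$. Store $y_1$, $y_2$ and $g$ as in Assumption 2.2. Evaluating $s_e$ or $\xi_e$, or performing a jump at $e$, then costs $O(q)$. Initialization and each refreshment cost $O(qm)$.

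Let $B=4\Lambda$. Each constraint divides time into its own windows. If $s_e=s$ at the start of a window, put
$$d=\tfrac12\min\{\max(s,\eta),\lambda_e^{-1/2}\}$$
and give the window length $d/(B\alpha_e)$. Within it, propose times at the constant rate
$$(1+B)\alpha_e\max\{|F_e(s-d)|,|F_e(s+d)|\}.$$
A proposal becomes a reflection or a thermalization with probability equal to the corresponding true rate divided by this rate. Proposals and window ends are kept in a priority queue.

As long as $|\xi_e|\le B$, the slack stays in $[s-d,s+d]$ during the window. Since $F_e$ is monotone, the proposal rate then dominates the total jump rate at $e$. The simulation can therefore be coupled to agree with the process until some $|\xi_e|$ first exceeds $B$.

### 3.4 The algorithm and its running time

**Algorithm 3.1.**

*Step 1.* Draw two groups of $N=\lceil C\Lambda\rceil$ independent points from $N(z,I/\lambda_0)$.

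*Step 2.* For each target after the first, treat the two groups in turn. Take $\hat s_e$ to be the median of $s_e$ over the *other* group and construct $\Sigma$. Move each point of the current group independently by the simulated dynamics for time $\tau=\Lambda^8$.

*Step 3.* Let $K_\eta=\{x:s_e(x)\ge\eta\text{ for all }e\}$. Go through one group, accepting a point $x$ with probability
$$\mathbf 1_{K_\eta}(x)\,e^{\lambda_*Q(x)-1/2}\prod_e(\eta/s_e(x))^{w_*}.$$
Return the first accepted point.

If no point is accepted, a step cannot be carried out, or $\eta^{-1/2}$ operations have been used, return $z$.

**Theorem 3.1.** *Under Assumptions 2.1 and 2.2, the law of the output is within $\varepsilon$ of the uniform distribution on $K$. The expected running time is $\tilde O(qm\sqrt{\mathcal T})$.*

**Theorem 3.2.** *Fix $\delta>0$. In the setting of Example 2.1, the uniform distribution on (FP) can be sampled to accuracy $\varepsilon$ in expected time $\tilde O(m^{3/2+\delta})$. The hidden constants and powers of $\Lambda$ depend on $\delta$.*

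**Theorem 3.3.** *Under Assumption 2.1, the uniform distribution on (TV) can be sampled to accuracy $\varepsilon$ in expected time $\tilde O(m\sqrt n)$.*

**Corollary 3.1.** *A uniform topological order of an acyclic graph with $n$ vertices and $m$ arcs can be sampled to accuracy $\varepsilon$ in expected time $(m+n)\sqrt n\,\log^{O(1)}(n/\varepsilon)$.*

## 4 Proofs

### 4.1 Proof of Theorem 3.1

The proof balances two quantities. A run at barrier weight $w$ costs about $\sqrt{m\mathcal T/w}$ elementary events (Lemma 4.5), while halving $w$ takes about $\sqrt{wm}$ runs. Their product does not depend on $w$. We first study the targets (Lemmas 4.1–4.3) and then the convergence of the dynamics (Lemma 4.4).

**Lemma 4.1.** *For $w_*\le w\le2n/m$ and $\lambda>0$, under $\pi_{w,\lambda}$,*
$$w\sum_e\mathbb E|\ell'(s_e)|+2\lambda\,\mathbb EQ\le3n,\qquad \operatorname{Var}(w\Phi)\le wm+1,\qquad \operatorname{Var}(\lambda Q)\le3n. \tag{4.1}$$

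*Proof.* Integration by parts, (3.1) and $s_e(z)\ge1$ give
$$n=\mathbb E[(x-z)\cdot\nabla V]=w\sum_e\mathbb E\big[|\ell'(s_e)|(s_e(z)-s_e)\big]+2\lambda\mathbb EQ\ \ge\ w\sum_e\mathbb E|\ell'(s_e)|-wm+2\lambda\mathbb EQ.$$
This is the first bound. By the Brascamp–Lieb and Cauchy–Schwarz inequalities,
$$\operatorname{Var}(w\Phi)\le w\sum_e\mathbb E\frac{\ell'(s_e)^2}{\ell''(s_e)}\le w\sum_e\mathbb E\big[1+\eta|\ell'(s_e)|\big]\le wm+1.$$
Likewise $\operatorname{Var}(\lambda Q)\le2\lambda\mathbb EQ$. ∎

Since $|\ell'|\ge1/\eta$ on $(-\infty,\eta]$, we also obtain
$$\pi_{w,\lambda}(K_\eta^c)\le3n\eta/w\le\eta^{1/2}. \tag{4.2}$$

**Lemma 4.2.**

1. *If the target $\pi'$ immediately precedes $\pi$, their distance is at most $1/20$, and $\pi'$ is within $\eta$ of a law $\nu\le8\pi$.*
2. *The first target is within $\eta$ of $N(z,I/\lambda_0)$.*
3. *A sample from the last target is accepted in Step 3 with probability at least $1/10$. Given acceptance, it is within $n\eta$ of uniform on $K$.*

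*Proof.* 1. Let the changing parameter go from $t$ to $t-\Delta$, and let $A$ be the logarithm of the normalizing constant as a function of this parameter. Put $D=n$ in the first stage and $D=tm+1$ in the second. By (4.1), $A''(u)\le3D/u^2$ on $[t-\Delta,2t]$. For $1\le r\le\Lambda$, Taylor's formula gives
$$\log\mathbb E_{\pi'}(d\pi'/d\pi)^r=A(t+r\Delta)+rA(t-\Delta)-(r+1)A(t)\le\frac{r^2}{100\Lambda^2}.$$
The case $r=1$ bounds the $\chi^2$ divergence and hence the distance. The case $r=\Lambda$ shows that $\pi'(d\pi'/d\pi>e^2)\le\eta$. Condition $\pi'$ on the complement of this event to obtain $\nu$.

2. Under the Gaussian, $s_e$ has mean at least $1$ and variance at most $R^2\eta^5$, so $\mathbb E\ell'(s_e)^2\le C\eta^{-2}$. The logarithmic Sobolev inequality bounds the relative entropy by $(2\lambda_0)^{-1}\mathbb E|w_0\nabla\Phi|^2\le Cn^2R^2\eta^3$. Apply Pinsker's inequality.

3. On $K_\eta$ we have $\lambda_*Q\le1/2$ and $\eta^2\le\eta/s_e\le1$, so the acceptance probability lies in $[e^{-3/2},1]$. Now use (4.2). An accepted point is uniform on $K_\eta$, and $K_\eta\supset\eta z+(1-\eta)K$. ∎

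The next lemma controls the local workload
$$\Gamma_e(x)=\alpha_e\Big(\frac1{\max(s_e,\eta)}+w|\ell'(s_e)|+\frac w{\hat s_e}+\sqrt{\lambda_e}+\lambda_e|s_e-\hat s_e|\Big)\ \ge\ \alpha_e|F_e|.$$

**Lemma 4.3.** *Let the reference slacks be admissible for a target $\pi$. Then $c_e\in[\eta^6,\eta^{-6}]$. If (2.1) holds and $\rho_e=\Lambda\min(\hat s_e,\alpha_e)$, then*
$$\mathbb E_\pi e^{|s_e-\hat s_e|/(C\rho_e)}\le C,\qquad \sum_e\mathbb E_\pi\Gamma_e\le\bar\Gamma:=C\Lambda\sqrt{m\mathcal T/w}. \tag{4.3}$$

*Proof.* We drop the index $e$ where possible. Let $\varrho$, $\mu$ and $\sigma$ be the density, mean and standard deviation of $s$.

Admissibility gives $|\ell'(\hat s)|\le4\mathbb E|\ell'(s)|$. Together with the two moment bounds in (4.1), it yields $\eta^{1/2}\le\hat s\le\eta^{-1}$, which gives the range of $c_e$. By Chebyshev's inequality, $|\hat s-\mu|\le2\sigma$. Thus (2.2) holds with $\hat s$ in place of $\mu$, and in particular
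$$\varrho(y)\le C/\hat s\qquad\text{for }y\le\hat s/2. \tag{4.4}$$
Moreover, $1/4\le\mathbb P(s<\eta)+C\hat s/\sigma$, so $\sigma\le C\hat s$ by (4.2).

It follows that the convex set $\{s_f\le C\Lambda\hat s_f\text{ for all }f\}$ has probability at least $1/2$. On this set $\nabla^2V\succeq(C\Lambda)^{-2}H\succeq(C\Lambda)^{-2}\Sigma^{-1}$. By the Brascamp–Lieb and Chebyshev inequalities, $s$ lies in some interval of length $C\Lambda\alpha$ with probability at least $1/4$. Since $\varrho\le C/\sigma$, we get $\sigma\le C\Lambda\alpha$. Hence $\sigma\le C\rho$, and the first bound in (4.3) follows.

We next bound the force exerted by the wall. Write $\varrho=e^{-w\ell-W}$, where $W$ is convex. Then $\operatorname{Cov}(w\ell'(s)+W'(s),s)=1$ by integration by parts, and $\operatorname{Cov}(W'(s),s)\ge0$. Therefore
$$w\,\mathbb E\big[|\ell'(s)-\ell'(\mu)|\,|s-\mu|\big]\le1.$$
As $\mathbb Es_-\le\eta^2\mathbb E|\ell'(s)|\le\eta$, we have $\mu\ge\hat s/8\ge2\eta$. On $\{s<\eta\}$ the integrand is at least $\mu|\ell'(s)|/4$, so
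$$w\,\mathbb E\big[|\ell'(s)|;\,s<\eta\big]\le C/\hat s. \tag{4.5}$$

For $s\ge\eta$ we have $w|\ell'(s)|\le1/s$. For $s<-\eta\log(1/w)$ we have $1/\eta\le w|\ell'(s)|$. Use (4.5) on the latter range, (4.4) from there up to $\hat s/2$, and the trivial bound above $\hat s/2$. This gives
$$\mathbb E\Big[\frac1{\max(s,\eta)}+w|\ell'(s)|\Big]\le\frac{C\Lambda}{\hat s}.$$
If $\lambda_e>0$, then $s=x_e$ and $\mathbb E|s-\hat s|\le3\sigma\le3\lambda^{-1/2}$. Altogether $\mathbb E\Gamma_e\le C\Lambda\alpha_e\sqrt{c_e/w}$. Sum over $e$, using the Cauchy–Schwarz inequality and $\sum_ec_e\alpha_e^2=\operatorname{tr}(H\Sigma)$. ∎

For the rest of this subsection we use linear coordinates in which $\Sigma=I$, so that $\alpha_e=|a_e|$.

**Lemma 4.4.** *Let $V=g\cdot x+\sum_e\psi_e(s_e)$ be strongly convex. Suppose that each $\psi_e$ is convex and $C^2$, and that $F_e=\psi_e'$ grows at most exponentially. Put $\pi\propto e^{-V}$ and $\mu=\pi\otimes N(0,I)$.*

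1. *The process of Section 3.2, started from $\mu$, does not explode and is stationary.*
2. *Suppose that, for some $\kappa\ge1$,*
$$\nabla^2V\succeq I/\kappa,\qquad |F_e|\le\kappa\alpha_e\psi_e''\quad\text{for all }e. \tag{4.6}$$
*If the law of $x_0$ is at most $9\pi$, then the law of $x_t$ is within $Ce^{-t/(C\kappa)}$ of $\pi$.*

*Proof.* 1. The deterministic flow preserves Lebesgue measure. Along it, the density of $\mu$ has logarithmic derivative $-\sum_e\alpha_eF_e\xi_e$. The net relative gain from reflections is $\sum_e\alpha_e[(F_e\xi_e)_--(F_e\xi_e)_+]$, which is the same quantity. The other jumps preserve $\mu$. Hence $\mu$ is a stationary solution of the integrated forward equation.

The law of the process killed at explosion is the minimal nonnegative solution of that equation, so it is at most $\mu$ at all times. The total jump rate is $\mu$-integrable, so the expected number of jumps in a bounded time interval is finite. Thus no mass is lost, and the law equals $\mu$.

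2. Norms and inner products are those of $L^2(\mu)$. Let $\mathcal L$ be the generator. Let $\Pi$ denote averaging over $v$, and $\Pi_e$ averaging over the component $\xi_e$ alone. Put
$$\mathcal E(f)=\|f-\Pi f\|^2+\sum_e\int\alpha_e|F_e|(f-\Pi_ef)^2\,d\mu.$$
For $f\in D(\mathcal L^*)$ we have
$$\langle f,\mathcal L^*f\rangle\le-\mathcal E(f). \tag{4.7}$$
To see this, remove from the process the refreshments and the part $\min(\alpha_e|F_e|,k)$ of each thermalization rate. The remaining process preserves $\mu$ by the same proof, so its generator and the adjoint are dissipative. The removed part is a bounded self-adjoint operator. Letting $k\to\infty$ gives (4.7).

The operator $\mathcal A=\Delta-\nabla V\cdot\nabla$ is essentially self-adjoint on $C_c^\infty$ in $L^2(\pi)$ [Wie85] and has spectral gap at least $1/\kappa$. For $u\in C_c^\infty$, integration by parts gives
$$\|\mathcal Au\|^2=\|\nabla^2u\|^2+\sum_e\int\psi_e''\,(a_e\cdot\nabla u)^2\,d\pi.$$
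By (4.6),
$$\|\nabla u\|^2\le\kappa\|\mathcal Au\|^2,\qquad \sum_e\int\frac{|F_e|}{\alpha_e}(a_e\cdot\nabla u)^2\,d\pi\le\kappa\|\mathcal Au\|^2. \tag{4.8}$$
The function $v\cdot\nabla u$ lies in $D(\mathcal L)$ by Dynkin's formula. Using $2\xi(F\xi)_+=F\xi^2+|F|\xi|\xi|$, we find
$$\mathcal L(v\cdot\nabla u)=\mathcal Au+(v\cdot\nabla^2u\,v-\Delta u)-v\cdot\nabla u-\sum_e(a_e\cdot\nabla u)h_e,$$
where $h_e=F_e(\xi_e^2-1)+|F_e|\xi_e(|\xi_e|+1)$.

The second and third terms are annihilated by $\Pi$ and have norms $\sqrt2\|\nabla^2u\|$ and $\|\nabla u\|$. Also $\Pi_eh_e=0$ and $\Pi_eh_e^2\le CF_e^2$. When pairing with $f$, we may therefore replace $f$ by $f-\Pi f$ in those two terms, and by $f-\Pi_ef$ in the $e$-th summand. The Cauchy–Schwarz inequality and (4.8) give
$$\big|\langle\mathcal L^*f,v\cdot\nabla u\rangle-\langle\Pi f,\mathcal Au\rangle\big|\le C\sqrt{\kappa\mathcal E(f)}\,\|\mathcal Au\|. \tag{4.9}$$
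By density, (4.9) holds for all $u\in D(\mathcal A)$.

Let $f_0\in D(\mathcal L^*)$ have mean zero, and set
$$f=e^{t\mathcal L^*}f_0,\qquad u=(-\mathcal A)^{-1}\Pi f,\qquad I(t)=\langle f,v\cdot\nabla u\rangle.$$
By (4.8), $|I|\le\frac12\sqrt\kappa\|f\|^2$. The vector field $j=\Pi(vf)$ satisfies $\|j\|\le\|f-\Pi f\|$. For $\phi\in C_c^\infty(\mathbb R^n)$,
$$\langle\nabla\partial_tu,\nabla\phi\rangle=\langle\mathcal L^*f,\phi\rangle=\langle j,\nabla\phi\rangle.$$
Hence $\langle f,v\cdot\nabla\partial_tu\rangle\le\|j\|^2\le\mathcal E(f)$. Together with (4.9), this gives, for an absolute constant $C_0\ge1$,
$$I'\le-\tfrac12\|\Pi f\|^2+C_0\kappa\,\mathcal E(f).$$
The functional $\|f\|^2+I/(C_0\kappa)$ lies between $\frac12\|f\|^2$ and $\frac32\|f\|^2$. By (4.7), its derivative is at most $-\|f\|^2/(2C_0\kappa)$. Consequently $\|f\|\le Ce^{-t/(C\kappa)}\|f_0\|$. This extends by density to all $f_0$ of mean zero. Take $f_0$ to be the initial relative density minus one. ∎

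Our targets satisfy (4.6) only on their typical set. The following proof modifies the potential elsewhere; the algorithm never uses the modification.

**Lemma 4.5.** *Let the reference slacks be admissible for a target $\pi$, let (2.1) hold, and let $x_0$ have law $\nu\le8\pi$. Then the simulated position at time $\tau$ is within $C\eta$ of $\pi$. Outside an event of probability $C\eta$, the expected cost is $\tilde O(q\sqrt{m\mathcal T/w})$.*

*Proof.* Consider first the stationary process. Since $\mathbb E\nabla V=0$, we have $|g|\le\sum_e\alpha_e\mathbb E|F_e|\le\bar\Gamma$. Pathwise,
$$\sup_{t\le\tau}\cosh\xi_e(t)\le\cosh\xi_e(0)+|g|\int_0^\tau\cosh\xi_e(t)\,dt+\sum_{\text{jumps at }t\le\tau}\cosh\xi_e(t).$$
At each fixed time the velocity is standard Gaussian and independent of the position. The right side therefore has mean at most $C\tau(1+\bar\Gamma)\le1/\eta$. Similarly, by (4.3),
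$$\mathbb E\sup_{t\le\tau}e^{|s_e-\hat s_e|/(C\rho_e)}\le C(1+\tau\alpha_e/\rho_e)\le1/\eta,$$
because $\alpha_e/\rho_e\le1+\sqrt{\mathcal T/w}$.

Put $r_e=C\Lambda\rho_e$, $J_e=[\hat s_e-r_e,\hat s_e+r_e]$ and $\Omega=\{s_e\in J_e\text{ for all }e\}$. By Markov's inequality, with probability at least $1-2\eta$ the stationary process stays in $\Omega$ and has all $|\xi_e|\le B$ up to time $\tau$. Starting from $\nu$, the failure probability is at most $16\eta$. Thus it suffices to study the exact process.

*Convergence.* Let $\tilde\varphi_e$ agree with $\varphi_e$ on $J_e$ and satisfy
$$\tilde\varphi_e''(s)=\varphi_e''\big(\min(s,\hat s_e+r_e)\big)\,e^{\operatorname{dist}(s,J_e)/r_e}.$$
Since $\varphi_e''$ is decreasing, $\tilde\varphi_e\ge\varphi_e$. Since $r_e\le C\Lambda^2\hat s_e$, we have $\tilde\varphi_e''\ge c_e/(C\Lambda^4)$ everywhere. Integrating from $\hat s_e$, the modified force satisfies
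$$|\tilde F_e(s)|\le2r_e\tilde\varphi_e''(s)\quad(s\le\hat s_e),\qquad |\tilde F_e(s)|\le r_ec_e+r_e\tilde\varphi_e''(s)\quad(s\ge\hat s_e).$$
As $r_e\le C\Lambda^2\alpha_e$ and $H\succeq I$, condition (4.6) holds for the modified potential with $\kappa=C\Lambda^6$.

Its Gibbs measure $\tilde\pi$ satisfies $\tilde\pi\ge\pi$ on $\Omega$. Hence $\tilde\pi$ is within $2\eta$ of $\pi$, and $\nu(\cdot\mid\Omega)\le9\tilde\pi$. The original and modified processes can be coupled to agree until they leave $\Omega$. Lemma 4.4 with $t=\Lambda^8$ proves the first assertion.

*Cost.* Consider a window of constraint $e$ before any $|\xi_f|$ has exceeded $B$. On $[s-d,s+d]$, the functions $\max(\cdot,\eta)$ and $|\ell'|$ vary by bounded factors, by (3.1). Also $\lambda_ed\le\sqrt{\lambda_e}$. Therefore the reciprocal length of the window and its proposal rate are both at most $CB\,\Gamma_e(x_t)$ at every time $t$ in the window.

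The expected number of windows and proposals is thus at most $m+CB\tau\bar\Gamma$. Each costs $\tilde O(q)$. There are $\tau$ refreshments on average, and $m\le\sqrt{m\mathcal T/w}$ because $w\le n/m$. ∎

**Proof of Theorem 3.1.** Ignore the limit on the number of operations for now. Consider one move of a group in Step 2, with target $\pi$ and preceding target $\pi'$. Suppose that all $2N$ points are independent, that those to be moved have law $\pi'$, and that the others have common law $\pi'$ or $\pi$.

By Lemma 4.2 and Hoeffding's inequality, the medians are admissible with probability at least $1-\eta$. Condition on the resting group and on $\Sigma$. Lemmas 4.2, 4.3 and 4.5 show that, outside an event of probability $CN\eta$, the moved group can be coupled with $N$ independent samples from $\pi$ that are independent of the resting group. Outside this event the expected cost is $\tilde O(q\sqrt{m\mathcal T/w})$.

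Glue these couplings along the schedule, and use Lemma 4.2 for Steps 1 and 3. Outside an event of probability at most $\eta^{3/4}$, the output equals a uniform point of $K$.

It remains to add up the costs outside this event. The first stage has $\tilde O(\sqrt n)$ targets with $w=n/m$, so it costs $\tilde O(qm\sqrt{\mathcal T})$. In the second stage, each of the $O(\Lambda)$ halvings of $w$ costs
$$\tilde O\Big(\sqrt{wm+1}\cdot q\sqrt{m\mathcal T/w}\Big)=\tilde O\big(qm\sqrt{\mathcal T}\big),$$
since $w\ge1/(2m\Lambda)$.

Finally, impose the limit of $\eta^{-1/2}$ operations. The exceptional event then adds at most $\eta^{1/4}$ to the expected time. By Markov's inequality, the limit is reached outside that event with probability at most $\eta^{2/5}$. The total error is at most $\eta^{3/4}+\eta^{2/5}\le\varepsilon$. ∎

### 4.2 Proof of Theorem 3.2

We need a matrix whose columns generate all circulations stably and whose rows are sparse. The construction alternates spanning trees with edge sparsification, as do the recursions in [ST14, CKL+22]. The budgets $p_e$ below serve the induction; initially $p_e=1/c_e$. A walk is identified with its signed edge-count vector, and $U_e$ denotes row $e$ of a matrix $U$.

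**Lemma 4.6.** *Fix $\delta\in(0,1/10)$. Let $G$ be a connected multigraph with at most $m$ edges, costs $c_e\in[\eta^{O(1)},\eta^{-O(1)}]$ and budgets $p_e>0$. In expected time $\tilde O(m^{1+4\delta})$ one can compute a matrix $U$, whose columns are circulations, such that:*

- *(a) every circulation $f$ equals $U\zeta$ for some $\zeta$ with $|\zeta|^2\le\sum_ef_e^2/p_e$;*
- *(b) $\sum_ec_e|U_e|^2\le\tilde O(m^\delta)\sum_ec_ep_e$;*
- *(c) every row has $\tilde O(m^{4\delta})$ nonzero entries.*

*Proof.* Let $G$ have $m'\le m$ edges. We reduce the problem to a graph with at most $m'/m^\delta$ edges, so there will be $O(1/\delta)$ levels. Put $k=\lceil C_1\gamma\Lambda m^\delta\rceil$, with $\gamma$ from (G3) and $C_1$ a large constant that may depend on $\delta$ and on the range of the costs.

*Step 1: a tree with terminals.* By (G1), find a spanning tree $T$ such that the numbers $L_e=c_e+c(P_e)$ satisfy
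$$\sum_ep_eL_e\le\tilde O(1)\sum_ep_ec_e. \tag{4.10}$$
Root $T$ and work upward from the leaves. Declare a vertex a *terminal* if it and its descendants not yet cut off have total degree in $G$ greater than $k$, and then cut them off. There are at most $2m'/k$ terminals. Each component of $T$ minus the terminals contains at most $k$ edge ends of $G$.

*Step 2: rerouting most edges.* We choose a set $S$ of non-tree edges and, for each edge $e$, a walk $W_e$ in $T\cup S$ from its tail to its head. For $e\in T\cup S$, let $W_e=e$. If $e\notin T$ and $P_e$ contains no terminal, let $W_e=P_e$.

For every other non-tree edge, assign each end to the first terminal met from that end along $P_e$. Extending $e$ at both ends along $P_e$ gives a walk $\hat e$ between these terminals, of cost at most $L_e$. Sort these edges into $O(\Lambda)$ classes, in each of which $L_e$ varies by a factor of at most two.

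Within a class, split the ends assigned to each terminal into groups of at most $k$, using as few groups as possible. There are at most $4m'/k$ groups, and the class forms a multigraph on them with maximum degree at most $k$. Delete loops, keep one edge from each parallel family, and apply (G3). Let $S$ be the union of the resulting subgraphs over all classes. Then $|S|=O(\gamma\Lambda m'/k)$.

Each remaining edge $e$ now has a path $e_1,\dots,e_r$ of edges of $S$ from its own class, with $0\le r\le\gamma$, joining its two groups. Let $W_e$ run along $T$ from the tail of $e$ to its terminal, then along $\hat e_1,\dots,\hat e_r$, and then along $T$ to the head of $e$. In all cases,
$$c(W_e)\le(2\gamma+1)L_e, \tag{4.11}$$
and $W_e$ consists of at most $\gamma$ edges of $S$ and at most $2\gamma+2$ tree paths.

An edge of $S$ lies on $O(\gamma k^2)$ walks, where one factor $k$ accounts for parallel edges. A tree edge $t$ lies on $O(\gamma k^3)$ walks. Indeed, apart from $W_t$, it is used only by segments that begin at one of the at most $k$ edge ends in the component containing a non-terminal endpoint of $t$.

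For $e\notin T\cup S$, define the circulation $\chi_e=\mathbf 1_e-W_e$. Every circulation $f$ decomposes as
$$f=\sum_{e\notin T\cup S}f_e\chi_e+f',\qquad f'=\sum_ef_eW_e, \tag{4.12}$$
where $f'$ is a circulation on $T\cup S$. If $S$ is empty, then $f'=0$ and the recursion stops.

*Step 3: the smaller graph.* Take the subtree of $T$ spanning the endpoints of $S$, and suppress its other vertices of degree two. The resulting tree $T'$ has at most $4|S|$ edges. Each is a path of $T$ and receives the cost of that path.

Define the load of a tree edge to be the sum over $e$ of $p_e$ times the number of its traversals by $W_e$. On each path forming an edge of $T'$, keep one edge of minimum load, and contract all other edges of $T$. This turns $T\cup S$ into $T'\cup S$, and each $W_e$ into a walk $W_e'$. By the choice of the kept edges,
$$\sum_ep_ec(W_e')\le\sum_ep_ec(W_e). \tag{4.13}$$

Partition the edges of $T'$ into paths by the heavy-path decomposition. For every dyadic interval of each such path, introduce a *shortcut* joining its endpoints, with the cost of the interval. There are at most $8|S|$ shortcuts. Each edge lies in $O(\log m)$ of them, and each path in $T'$ is a concatenation of $O(\log^2m)$ of them.

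Rewrite each $W_e'$ as a walk $W_e''$ of the same cost, made of at most $h=O(\gamma\log^2m)$ shortcuts and edges of $S$. Let $G'$ consist of $S$ and the shortcuts used. It contains $T'$, so it is connected. It has at most $9|S|\le m'/m^\delta$ edges, and its costs are sums of at most $m$ old costs.

If $W_e''$ traverses $e'$ exactly $N_{ee'}$ times, give $e'$ the budget $p'_{e'}=h\sum_ep_eN_{ee'}$. By (4.10), (4.11) and (4.13),
$$\sum_{e'}c_{e'}p'_{e'}\le\tilde O(\gamma^2)\sum_ec_ep_e. \tag{4.14}$$

Let $X$ map flows on $G'$ to flows on $G$ by expanding each shortcut into its path in $T$. The vector $f''=\sum_ef_eW_e''$ is a circulation on $G'$, because contraction and shortcutting preserve the conservation of $f'$. The circulations $Xf''$ and $f'$ are supported on $T\cup S$ and agree on $S$, so $Xf''=f'$. By the Cauchy–Schwarz inequality,
$$\sum_{e'}\frac{(f''_{e'})^2}{p'_{e'}}\le\frac1h\sum_{e'}\sum_eN_{ee'}\frac{f_e^2}{p_e}\le\sum_e\frac{f_e^2}{p_e}. \tag{4.15}$$

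*Step 4: recursion.* Construct $U'$ for $G'$. Let the columns of $U$ be $\sqrt{2p_e}\,\chi_e$ for $e\notin T\cup S$, together with the columns of $\sqrt2\,XU'$. Property (a) follows from (4.12), (4.15) and (a) for $U'$.

A walk $W_e$ traverses any edge $O(\gamma)$ times, and each row of $X$ has $O(\log m)$ nonzero entries, all equal to $\pm1$. Hence
$$\sum_tc_t|U_t|^2\le O(\gamma)\sum_ep_e\big(c_e+c(W_e)\big)+O(\log m)\sum_{e'}c_{e'}|U'_{e'}|^2.$$
By (4.10), (4.11) and (4.14), each level multiplies the constant in (b) by $\tilde O(\gamma^2)$. The number of nonzero entries in a row is at most $O(\gamma k^3)$ plus $O(\log m)$ times the corresponding bound for $U'$. Since there are $O(1/\delta)$ levels and $\gamma=m^{o(1)}$, properties (b) and (c) follow.

The walks of one level have total length $O(\gamma^2k^3m)$ edges. They and the rows of $U$ can therefore be written out explicitly within the stated time. ∎

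**Proof of Theorem 3.2.** Displacements within (FP) are circulations. The quadratic form of $H$ on them is $\sum_ec_ef_e^2$, where $c_e$ is now the sum of the two weights belonging to arc $e$. Arcs with constant flow may be given weight $1$.

Apply Lemma 4.6 with $p_e=1/c_e$, and let $\Sigma$ be the covariance of $U\zeta$ for a standard Gaussian vector $\zeta$. For any linear functional $a$, property (a) gives
$$a\cdot H^{-1}a=\sup_f\frac{(a\cdot f)^2}{\sum_ec_ef_e^2}\le\sup_\zeta\frac{(a\cdot U\zeta)^2}{|\zeta|^2}=a\cdot\Sigma a,$$
where $f$ ranges over nonzero circulations. Property (b) gives $\operatorname{tr}(H\Sigma)=\tilde O(m^{1+\delta})$.

To maintain $y$, store $U^\top y$. An update adds a multiple of one row of $U$, and a query takes the scalar product with one row. The flows on all arcs are recovered from the coordinates in linear time. By (c), Assumption 2.2 holds with $q=\tilde O(m^{4\delta})$. Theorem 3.1 gives time $\tilde O(m^{3/2+9\delta/2})$. Replace $\delta$ by $\delta/5$. ∎

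### 4.3 Proof of Theorem 3.3

We verify Assumption 2.2 with $q=\tilde O(1)$ and $\mathcal T=\tilde O(n)$. The reduction to a Laplacian combines diagonal scaling, as in [DS08, AJSS19], with the double cover of [Gre96].

**Proof of Theorem 3.3.** *Scaling.* Change signs in each $a_e$ with two nonzero entries so that these entries have opposite signs, and let $\bar H$ be the resulting version of $H$. Its off-diagonal entries are nonpositive. Because of the constraints $x_i\ge0$, we have $\eta^6I\preceq\bar H\preceq\eta^{-7}I$.

For $t\ge0$, the matrix $\bar H_t=\bar H+tI$ therefore has a nonnegative inverse. If all entries of $\bar H_td$ lie in $[1/2,3/2]$, then $d>0$, and $D\bar H_tD$ is diagonally dominant for $D=\operatorname{diag}(d)$.

For $t=\eta^{-8}$, the matrix $\bar H_t$ is itself diagonally dominant. Given a scaling for $t$, we can solve systems in $\bar H_t$ by (G2). Since $\bar H_{t/2}\preceq\bar H_t\preceq2\bar H_{t/2}$, we can then solve $\bar H_{t/2}d=\mathbf 1$ to the required accuracy with $O(\Lambda)$ preconditioned iterations. After $O(\Lambda)$ halvings we have $t\le\eta^6$, and one more step of the same kind gives a scaling for $\bar H$.

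*The double cover.* Substitute $x=Dy$. If $a_e$ is supported on $\{i,j\}$, put $\omega_e=c_e|a_{ei}a_{ej}|d_id_j$ and $\sigma_e=\operatorname{sign}(a_{ei}a_{ej})$. Expanding the squares gives
$$x\cdot Hx=\sum_e\omega_e(y_i+\sigma_ey_j)^2+\sum_i\theta_iy_i^2,\qquad\theta_i=d_i(\bar Hd)_i>0,$$
where the first sum is over the constraints with two variables.

Form a graph on $\{0,\pm1,\dots,\pm n\}$. For each such constraint, include the edges $\{i,-\sigma_ej\}$ and $\{-i,\sigma_ej\}$ with weight $\omega_e/2$. Join $\pm i$ to $0$ with weight $\theta_i/2$. Let $L$ be the Laplacian with the row and column of $0$ deleted, and let $(Jy)_{\pm i}=\pm y_i$. Then $J^\top LJ=DHD$, and $L$ commutes with the orthogonal projection $P=\frac12JJ^\top$. With $E=\frac12DJ^\top$, it follows that
$$H^{-1}=EL^{-1}E^\top,\qquad E^\top HE=PLP\preceq L.$$

*The tree.* Sparsify the graph by (G2), and apply (G1) to the sparsifier with lengths reciprocal to the weights. Let $L_T$ be the corresponding Laplacian of the tree. Then $L_T\preceq L$. Also $\operatorname{tr}(LL_T^{-1})$ is at most twice the total stretch of the sparsifier, which is $\tilde O(n)$. Thus $\Sigma=EL_T^{-1}E^\top$ satisfies (2.1) with $\mathcal T=\tilde O(n)$.

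A Gaussian vector with covariance $L_T^{-1}$ has independent increments along the tree, so it can be drawn in linear time. Each $E^\top a_e$ has at most four nonzero entries. It remains to add to one coordinate of a vector $Y$ and to read one coordinate of $L_T^{-1}Y$. These operations are, respectively, a weighted update and a sum along a path to the root. Both take polylogarithmic time with the tree data structure of [KOSZ13]. Apply Theorem 3.1. ∎

**Proof of Corollary 3.1.** Let $K$ consist of the points of $[0,n+1]^n$ with $x_i\le x_j$ for every arc $(i,j)$. Assumption 2.1 holds with $R=n+1$ and $z$ the vector of positions in any topological order. Each topological order corresponds to a simplex in $K$, and these simplices have equal volume. Apply Theorem 3.3 and sort the coordinates. ∎

## 5 Conclusions

We have shown that flow polytopes and two-variable polytopes can be sampled from a cold start in subquadratic time, with essentially the exponents of the interior-point methods in [DS08] and [LS14]. For linear extensions, the bound improves on [Wan26] when the generating graph has at most $n^{3/2-c}$ arcs for some $c>0$. For denser graphs it does not.

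Several questions remain. Our bounds count real arithmetic operations; we have not analyzed bit complexity or tried to reduce the powers of the logarithms. The factor $m^\delta$ for flows comes only from Lemma 4.6, and a polylogarithmic version of that lemma would remove it. We do not reach the almost linear time of [CKL+22]. That would appear to require both a shorter annealing path and a faster relaxation bound at small barrier weight.
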